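\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\PCSP}{PCSP}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dig}{dig}
\DeclareMathOperator{\first}{first}
\DeclareMathOperator{\err}{err}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\F}{\mathbb F_3}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\BLP}{\mathrm{BLP}}
\newcommand{\SDP}{\mathrm{SDP}}
\newcommand{\SAC}{\mathrm{SinglAC}}
\newcommand{\SBLP}{\mathrm{SinglBLP}}
\newcommand{\Lead}{\mathrm{Lead}}
\newcommand{\Zero}{\mathrm{Zero}}
\newcommand{\Eq}{\mathrm{Eq}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}{Open question}
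\newtheorem*{RestateMain}{Theorem~\ref{THMMain}}
\newtheorem*{RestateRobust}{Theorem~\ref{THMRobust}}
\newtheorem*{RestateExact}{Theorem~\ref{THMExact}}

\title{Finite roundings and robust satisfiability of promise CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An algorithm for a (promise) constraint satisfaction problem is robust if it satisfies almost all constraints of every almost satisfiable instance. Brakensiek, Guruswami, and Sandeep conjectured that a promise CSP has a robust polynomial-time algorithm exactly when the basic semidefinite relaxation solves it. We disprove this conjecture, assuming only $\mathrm P\neq\mathrm{NP}$. For every $\eta>0$ we give a template on three elements that is solved even by the basic linear program, while for every $\eps>0$ it is NP-hard to satisfy more than an $\eta$ fraction of the constraints of a $(1-\eps)$-satisfiable instance. We also apply Zhuk's idea of simplifying a rounding into a finite structure by a Ramsey argument. This proves the conjecture, with loss $O(1/\log(1/\eps))$, for all templates solved by singleton arc-consistency. It also shows that the semidefinite relaxation solves every template solved by singleton linear programming. The simplified rounding may still read the digits of rational numbers, as the rounding in our counterexample does.
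\end{abstract}

\section{Introduction}

\subsection{Robust satisfiability}

A \emph{PCSP template} is a pair $(\A,\B)$ of finite relational structures in one finite signature with a homomorphism $\A\to\B$. An \emph{instance} $\mathcal I$ consists of finitely many variables and constraints $R(x_1,\dots,x_k)$, which carry positive rational weights summing to 1. The \emph{value} of an assignment into $A$ or $B$ is the weight of the constraints it satisfies. We write $\val_{\A}(\mathcal I)$ and $\val_{\B}(\mathcal I)$ for the optimal values. The \emph{promise constraint satisfaction problem} $\PCSP(\A,\B)$ is to tell $\val_{\A}(\mathcal I)=1$ from $\val_{\B}(\mathcal I)<1$, and $\CSP(\A)$ is the case $\A=\B$.

Following Zwick \cite{Zwick}, we call an algorithm \emph{robust with loss $\Delta(\eps)$} if
\begin{enumerate}
\item[(1)] given $\eps>0$ and an instance with $\val_{\A}(\mathcal I)\ge 1-\eps$, it finds in polynomial time an assignment into $B$ of (expected) value at least $1-\Delta(\eps)$;
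\item[(2)] $\Delta(\eps)\to0$ as $\eps\to0$.
\end{enumerate}
For ordinary CSPs such algorithms are governed by the basic semidefinite relaxation ($\SDP$).

\begin{thm}[\cite{BartoKozik,Hastad,DalmauKrokhin,ThapperZivny}]\label{THMBK}
Suppose $\mathrm P\neq\mathrm{NP}$. Then $\CSP(\A)$ has a deterministic robust algorithm if and only if it has bounded width, and this happens if and only if $\SDP$ solves it.
\end{thm}

The algorithm is due to Barto and Kozik, and its randomized version has loss $O(\log\log(1/\eps)/\log(1/\eps))$. Brakensiek, Guruswami, and Sandeep observed that bounded width is not the right condition for promise problems, and proposed that the other condition is.

\begin{conj}[Conjecture 1.5 in \cite{BGS}]\label{CONJ}
If $\SDP$ solves $\PCSP(\A,\B)$, then $\PCSP(\A,\B)$ has a robust algorithm. Otherwise it has none, unless $\mathrm P=\mathrm{NP}$.
\end{conj}

The second half follows from Raghavendra's theorem \cite{Raghavendra} under the Unique Games Conjecture (UGC), so the substance is in the first half. It was verified in \cite{BGS} for Boolean templates with majority or alternating threshold polymorphisms. Brakensiek, Ciardo, Guruswami, Potechin, and \v Zivn\'y \cite{BCGPZ} improved the loss for majority and treated plurality and other separable families on larger domains.

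\subsection{Finite roundings}

If a relaxation solves $\PCSP(\A,\B)$, then its relaxed values, such as sets, distributions, or tuples of vectors, can be coloured by the finite set $B$ so that relaxed solutions become true ones \cite{BBKO,BGS}. We call such a colouring a \emph{finite rounding}. Conjecture~\ref{CONJ} says, informally, that a finite rounding of $\SDP$ can always be traded for one that tolerates small errors.

Zhuk \cite{Zhuk} found a general way of trading one finite rounding for a better one. As there are only finitely many colours, the Hales--Jewett theorem yields a family of relaxed values on which the rounding ignores most of its input. He used this to characterize singleton arc-consistency ($\SAC$) and the singleton version ($\SBLP$) of the basic linear program ($\BLP$) by \emph{palette polymorphisms}, building on \cite{CDG,CLAP}. Robust algorithms and $\SDP$ are not studied in \cite{Zhuk}. We apply the idea to them in Section~\ref{SECRamsey}.

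Finite roundings of $\BLP$ are already known to behave badly in another sense: Larrauri \cite{Larrauri} built templates for which none of them is computable. That result concerns exact solutions and does not exclude robust algorithms.

\subsection{Main results}

Our main result refutes Conjecture~\ref{CONJ}.

\begin{thm}\label{THMMain}
For every $\eta>0$ there exists a PCSP template $(\A,\B)$ with one relation and $|A|=|B|=3$ such that
\begin{enumerate}
\item[(1)] $\BLP$, and therefore $\SDP$, solves $\PCSP(\A,\B)$;
\item[(2)] for every $\eps>0$ it is NP-hard to distinguish instances with $\val_{\A}(\mathcal I)\ge1-\eps$ from instances with $\val_{\B}(\mathcal I)\le\eta$.
\end{enumerate}
\end{thm}

For $\eta<1$ such a template has no deterministic robust algorithm unless $\mathrm P=\mathrm{NP}$, and no randomized one unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The proof does not use the UGC. The rounding in (1) is explicit, so for satisfiable instances a solution can even be found in polynomial time.

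The Ramsey argument gives two positive results. Table~\ref{TableResults} summarizes the picture.

\begin{thm}\label{THMRobust}
Suppose $\SAC$ solves $\PCSP(\A,\B)$. Then $\PCSP(\A,\B)$ has a randomized robust algorithm with loss $O(1/\log(1/\eps))$.
\end{thm}

\begin{thm}\label{THMExact}
Suppose $\SBLP$ solves $\PCSP(\A,\B)$. Then $\SDP$ solves $\PCSP(\A,\B)$.
\end{thm}

Under the UGC the loss in Theorem~\ref{THMRobust} is optimal already for Horn-SAT \cite{GuruswamiZhou}. Since $\SAC$ solves every CSP of bounded width \cite{Kozik}, the theorem extends the randomized algorithm of Barto and Kozik to promise templates. For ordinary CSPs we claim nothing new, and refer to Brady's notes \cite{Brady} for the removal of the $\log\log$ factor.

\begin{table}[ht]
\centering
\caption{What follows if a relaxation solves $\PCSP(\A,\B)$}\label{TableResults}
\medskip
\begin{tabular}{|c|c|c|}
\hline
Relaxation & $\SDP$ solves the problem & Robust satisfiability\\
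\hline
$\SAC$ & yes (Theorem~\ref{THMExact}) & loss $O(1/\log(1/\eps))$ (Theorem~\ref{THMRobust})\\
$\BLP$ & yes & can be NP-hard (Theorem~\ref{THMMain})\\
$\SBLP$ & yes (Theorem~\ref{THMExact}) & can be NP-hard (Theorem~\ref{THMMain})\\
$\SDP$ & yes & can be NP-hard (Theorem~\ref{THMMain})\\
\hline
\end{tabular}
\end{table}

\subsection{Palette polymorphisms and the counterexample}

A relaxed value of a singleton algorithm is a word, with one letter for every run of the underlying algorithm. The letters are sets for $\SAC$ and rational distributions for $\SBLP$. We take Zhuk's argument one step further and obtain a rounding that sees only which letters occur, and in what order they first appear.

There are finitely many sets, so for $\SAC$ the rounding now depends on a finite amount of ordinal data. An approximate $\SDP$ solution supplies these data with few mistakes. For $\SBLP$ an exact $\SDP$ solution still supplies a suitable order. However, the rounding may depend on the letters themselves, and nothing forces it to treat close rational numbers alike.

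We build our template from a colouring that Ramsey arguments cannot simplify. The classical one is Rado's colouring of a number by its last nonzero digit \cite{Rado}. Write the weights of a distribution in base 3, after clearing denominators, and read the vectors of digits as a word. The first nonzero letter is a linear form over $\F$, and it determines the colour of a weighted sum whenever it does not vanish. Our template remembers only this form. The rule has the same shape as the palette functions in \cite[Section 6.2]{Zhuk}, which look for the first block where a certain count is odd.

The hardness proof itself uses no Ramsey theorem. Its difficulty is that the form may vanish on everything we query. We divide the labels of a long code into blocks of random sizes and show that the form is rarely symmetric within the blocks. After that a few random vectors detect the form, and the methods of \cite{BLR,Hastad,Khot} apply.

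\subsection{Structure of the paper}

Section~\ref{SECPrelim} fixes the notation and recalls the relaxations and Zhuk's characterization. In Section~\ref{SECRamsey} we simplify the roundings and prove Theorems~\ref{THMRobust} and~\ref{THMExact}. Section~\ref{SECCounter}, which can be read independently of Section~\ref{SECRamsey}, defines the counterexample and proves Theorem~\ref{THMMain}.

\section{Preliminaries}\label{SECPrelim}

We put $[n]=\{1,\dots,n\}$ and write $\pi_j$ for the $j$-th projection of tuples. Given a map $\sigma\colon D\to D'$ and a vector $\lambda$ indexed by $D$, we define the vector $\sigma\lambda$ by $(\sigma\lambda)_{d'}=\sum_{\sigma(d)=d'}\lambda_d$. Thus $\lambda\cdot(u\circ\sigma)=(\sigma\lambda)\cdot u$. A \emph{polymorphism} of $(\A,\B)$ is a homomorphism from a finite power of $\A$ to $\B$.

\textbf{Relaxations.} A \emph{BLP solution} gives a probability distribution $p_x$ on $A$ to each variable, and a distribution $p_C$ on $R^{\A}$ to each constraint $C=R(x_1,\dots,x_k)$, so that $\pi_jp_C=p_{x_j}$ for all $j$. These conditions are linear with rational coefficients. Hence a real solution can be replaced by a rational one without enlarging the supports.

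An \emph{SDP solution} consists of a unit vector $v_0$ in a Euclidean space, vectors $v_{x,a}$ for variables $x$ and $a\in A$, and vectors $v_{C,t}$ for constraints $C=R(x_1,\dots,x_k)$ and $t\in A^k$, such that
\begin{itemize}
\item the vectors of each variable, and those of each constraint, are pairwise orthogonal and sum to $v_0$;
\item $\sum_{t\colon t_j=a}v_{C,t}=v_{x_j,a}$ for all $C$, $j$, and $a$.
\end{itemize}
See \cite{BGS,BHZ} for this form of the relaxation. The \emph{error} of $C$ is $\sum_{t\notin R^{\A}}\|v_{C,t}\|^2$, and the solution is \emph{exact} if all errors are 0.

We say that $\BLP$ (respectively, $\SDP$) \emph{solves} $\PCSP(\A,\B)$ if $\val_{\B}(\mathcal I)=1$ for every instance with a BLP solution (respectively, an exact SDP solution). The squared norms of an exact SDP solution form a BLP solution, so $\SDP$ solves whatever $\BLP$ does.

The \emph{singleton version} of an algorithm keeps deleting a value $a$ from the domain of a variable $x$ whenever the algorithm rejects the current instance with $x$ fixed to $a$. It accepts if no domain becomes empty. We use $\SAC$ and $\SBLP$ only through Theorem~\ref{THMZhuk} below.

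\textbf{Words.} There are two kinds of letters over a finite set $D$. A \emph{set letter} is a nonempty subset of $D$. An \emph{$m$-letter} is a distribution on $D$ whose values are multiples of $1/m$. A letter is \emph{pure} if it is supported on one element. A word is \emph{palette} if every element in the support of one of its letters also occurs in the word as a pure letter. A map $D\to D'$ acts on words letter by letter, and it sends palette words to palette words.

Divide the arguments of $f\colon A^{mN}\to B$ into $N$ blocks of size $m$. Recording the set of entries of each block turns a tuple into a word of set letters. Recording their frequencies turns it into a word of $m$-letters. We call $f$ \emph{palette totally symmetric} (respectively, \emph{palette symmetric}) if, on the tuples whose words are palette, its value depends only on the first word (respectively, the second word).

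\begin{thm}[Table 1 in \cite{Zhuk}]\label{THMZhuk}
$\SAC$ solves $\PCSP(\A,\B)$ if and only if for all $m$ and $N$ there is a palette totally symmetric polymorphism with $N$ blocks of size $m$. The same holds for $\SBLP$ and palette symmetric polymorphisms.
\end{thm}

\section{Rounding by first appearances}\label{SECRamsey}

In this section we simplify palette polymorphisms and apply the result to SDP solutions, first approximate and then exact.

\subsection{The Ramsey argument}

For a word $w$, let $\first(w)$ be the word obtained by keeping only the first occurrence of each letter. A surjection $s\colon[N]\to[k]$ is \emph{rigid} if $\min s^{-1}(1)<\dots<\min s^{-1}(k)$. Every word $w$, viewed as a function on $[N]$, factors uniquely as $w=\first(w)\circ s$ with $s$ rigid. In place of the Hales--Jewett theorem we use the following strengthening.

\begin{thm}[Graham--Rothschild theorem, \cite{GR}]\label{THMGR}
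For all $k\le\ell$ and $c$ there exists $N$ with the following property. For every colouring of the rigid surjections $[N]\to[k]$ with $c$ colours, there is a rigid surjection $r\colon[N]\to[\ell]$ such that $s\circ r$ has the same colour for all rigid surjections $s\colon[\ell]\to[k]$.
\end{thm}

Rigid surjections are closed under composition. Hence, applying the theorem $\ell$ times, we can get one $r$ that works for all $k\le\ell$ at once.

\begin{lem}\label{LEMFirst}
Suppose that either $\SAC$ solves $\PCSP(\A,\B)$ and we use set letters, or $\SBLP$ solves it and we use $m$-letters for a fixed $m$. Then there is a function $g$ from palette words over $A$ without repeated letters to $B$ such that
$$\bigl(g(\first(\pi_1W)),\dots,g(\first(\pi_kW))\bigr)\in R^{\B}$$
for every $k$-ary relation symbol $R$ and every nonempty palette word $W$ over $R^{\A}$.
\end{lem}

\begin{proof}
In the case of set letters, let $m$ be at least $|A|$ and every $|R^{\A}|$. In both cases each letter can be written as a block of size $m$. By Theorem~\ref{THMZhuk}, for every $N$ there is a function $\chi$ from palette words of length $N$ over $A$ to $B$ such that
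\begin{equation}\label{EQChi}
(\chi(\pi_1W),\dots,\chi(\pi_kW))\in R^{\B}
\end{equation}
for all $R$ and all palette words $W$ of length $N$ over $R^{\A}$.

Let $\ell$ bound the number of letters over $A$ and over each $R^{\A}$. For $i\le\ell$, colour a rigid surjection $s\colon[N]\to[i]$ by the function $e\mapsto\chi(e\circ s)$, where $e$ ranges over the palette words of length $i$ without repeated letters. Since $B$ is finite, the number of colours is bounded independently of $N$. Choose $N$ large, and take $r\colon[N]\to[\ell]$ from Theorem~\ref{THMGR} for all $i\le\ell$. Then for palette words $w$ of length $\ell$ the value $\chi(w\circ r)$ depends only on $\first(w)$. Call this value $g(\first(w))$.

Let $W$ be a palette word over $R^{\A}$. Deleting or appending a letter that has already occurred does not change any $\first(\pi_jW)$. So we may assume that $W$ has length $\ell$, and apply (\ref{EQChi}) to $W\circ r$.
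\end{proof}

\subsection{Approximate solutions}

We list the subsets of each domain by decreasing weight. The random threshold below goes back to \cite{Zwick}, and the Gaussian perturbation to \cite{CMM}. Ordering sets by their SDP weights is used for ordinary CSPs in \cite{BartoKozik,Brady}, together with absorption theory. Lemma~\ref{LEMFirst} replaces that theory, which relies on composing polymorphisms.

\begin{RestateRobust}
Suppose $\SAC$ solves $\PCSP(\A,\B)$. Then $\PCSP(\A,\B)$ has a randomized robust algorithm with loss $O(1/\log(1/\eps))$.
\end{RestateRobust}

\begin{proof}
Take $g$ from Lemma~\ref{LEMFirst}. It is a finite table depending only on the template. Let $n$ be the maximum of $|A|^k$ over the arities $k$, and assume that $\eps<n^{-4}$. As usual, we disregard numerical precision.

Find an SDP solution whose weighted average error is at most $2\eps$. Choose $\tau$ so that $\ln\tau$ is uniform in $[\frac12\ln\eps,\frac14\ln\eps]$, choose a standard Gaussian vector $\zeta$, and put
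$$q(v)=\langle v,\,v_0+\sqrt\tau\,\zeta\rangle.$$
For a variable $x$ let $S_x=\{a\mid\|v_{x,a}\|^2>\tau\}$, which is nonempty as $\tau<1/n$. Let $w_x$ list all nonempty $T\subseteq S_x$ in decreasing order of $\sum_{a\in T}q(v_{x,a})$. Ties have probability 0. The word $w_x$ is palette, and the algorithm assigns $g(w_x)$ to $x$.

The constraints of error greater than $\sqrt\eps$ have total weight at most $2\sqrt\eps$. Fix any other constraint $C=R(x_1,\dots,x_k)$, and put
$$p_t=\|v_{C,t}\|^2,\qquad q_t=q(v_{C,t}),\qquad Q=\{t\mid p_t>\tau\},\qquad \alpha=\sum_{t\notin Q}p_t.$$
Then $\varnothing\neq Q\subseteq R^{\A}$. Given $\tau$, the $q_t$ are independent Gaussians with mean $p_t$ and variance $\tau p_t$. Consider the following conditions:
\begin{enumerate}
\item[(a)] $\alpha\le\tau$;
\item[(b)] $q_t>0$ for every $t\in Q$;
\item[(c)] for every $j$, the nonempty sets $T\subseteq\pi_j(Q)$ are ordered in the same way by $\sum_{t\in Q,\,t_j\in T}q_t$ and by $\sum_{t\in A^k,\,t_j\in T}q_t$.
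\end{enumerate}
Assume that they hold, and let $W$ list all nonempty subsets of $Q$ in decreasing order of the sum of the $q_t$. By (a), $S_{x_j}=\pi_j(Q)$. By (b), the first letter of $W$ with projection $T$ is $\{t\in Q\mid t_j\in T\}$. Hence (c) gives $\first(\pi_jW)=w_{x_j}$, and $C$ is satisfied by Lemma~\ref{LEMFirst}.

To bound the probability of failure, first fix $\tau$ and put
$$\theta=\sum_{t\colon p_t>0}\min\bigl\{\sqrt{p_t/\tau},\sqrt{\tau/p_t}\bigr\}.$$
We have $\sqrt{\alpha/\tau}\le\theta$, so (a) fails only if $\theta>1$. By Markov's inequality, (b) fails with probability at most $\sum_{t\in Q}\sqrt{\tau/p_t}\le\theta$.

Now assume (a), and take $j$ and distinct $T,T'\subseteq\pi_j(Q)$. Write the difference of their sums over $A^k$ as $X+Y$, where $X$ collects the terms with $t\in Q$. Then $X$ is Gaussian with variance at least $\tau^2$, so its density is less than $1/(2\tau)$. The variable $Y$ is independent of $X$, and $\E|Y|\le\alpha+\sqrt{\tau\alpha}$. The two orders can disagree on $T,T'$ only if $|X|\le|Y|$, and
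$$\Pr[\,|X|\le|Y|\,]\le\frac{\E|Y|}{\tau}\le2\sqrt{\alpha/\tau}\le2\theta.$$
There are boundedly many triples $(j,T,T')$. Thus, given $\tau$, the constraint $C$ is violated with probability $O(\theta)$.

Finally, the term of $\theta$ for $t$ equals $e^{-|\ln\tau-\ln p_t|/2}$, and its integral over all real values of $\ln\tau$ is 4. Hence $\E\theta\le16n/\ln(1/\eps)$.
\end{proof}

\subsection{Exact solutions}

\begin{RestateExact}
Suppose $\SBLP$ solves $\PCSP(\A,\B)$. Then $\SDP$ solves $\PCSP(\A,\B)$.
\end{RestateExact}

\begin{proof}
Fix an instance with an exact SDP solution. We call its variables and constraints \emph{nodes}. For a node $c$, let $D_c$ be the set of all $t$ with $v_{c,t}\neq0$, let $p_c(t)=\|v_{c,t}\|^2$, and let $V_c$ be the span of these vectors. For each $C=R(x_1,\dots,x_k)$ and each $j$, we join $C$ to $x_j$ by an \emph{arc}, which carries the surjection $\pi=\pi_j\colon D_C\to D_{x_j}$.

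A \emph{letter at $c$} is a rational distribution on $D_c$, and a \emph{column} $q$ consists of a letter $q_c$ at every node. A finite sequence of columns is \emph{admissible} if, for each of its columns $q$ and each arc from $C$ to $x$, either $\pi q_C=q_x$, or both $\pi q_C$ and $q_x$ occur at $x$ in earlier columns. Let $W_c$ be the word read at $c$. By induction on the length, an admissible sequence satisfies $\first(\pi W_C)=\first(W_x)$ for every arc. A concatenation of admissible sequences is admissible.

Call a letter at $c$ \emph{reachable} if it occurs at $c$ in some admissible sequence. We will show that every letter is reachable. Then one admissible sequence contains all pure letters at all nodes, so all its words are palette. Apply Lemma~\ref{LEMFirst} with a common denominator $m$ of its letters. The assignment $x\mapsto g(\first(W_x))$ satisfies every constraint.

We use the following rule.
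\begin{enumerate}
\item[($*$)] Suppose a set $U$ of nodes contains, with each variable, all constraints on it. Suppose letters $(z_c)_{c\in U}$ satisfy $\pi z_C=z_x$ on the arcs inside $U$, and $\pi z_C$ is reachable at $x$ for every arc from $C\in U$ to $x\notin U$. Then all $z_c$ are reachable.
\end{enumerate}
To see this, let $q^0$ be a column that is a BLP solution. Concatenate sequences reaching the letters $\pi z_C$, then append $q^0$, and then the column equal to $z$ on $U$ and to $q^0$ elsewhere.

Assume that some letter is unreachable. The \emph{mass} of a letter $q$ at $c$ is $p_c(\supp q)$. Let $\omega$ be the largest mass of an unreachable letter. Let $\varphi^*$ be the infimum of
$$\varphi(q)=\sum_{t\in\supp q}p_c(t)\ln\frac{p_c(t)}{q(t)}$$
over the unreachable letters of mass $\omega$ at all nodes. Choose a minimizing sequence with a fixed node $c_0$ and a fixed support $S$ that converges to a real distribution $q^*$. As $\varphi$ is bounded on this sequence, $\supp q^*=S$ and $\varphi(q^*)=\varphi^*$. Put
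$$u=\sum_{t\in S}\frac{q^*(t)}{p_{c_0}(t)}\,v_{c_0,t}.$$

Let $U$ be the connected component of $c_0$ in the graph induced on $\{c\mid u\in V_c\}$. Since $V_x\subseteq V_C$ on every arc, $U$ is closed as required in ($*$). For $c\in U$ write $u=\sum_{t\in D_c}h_c(t)v_{c,t}$. On the arcs inside $U$ we have $h_C=h_x\circ\pi$, so the law of $h_c$ under $p_c$ is the same for all $c\in U$. Therefore $q^*_c=h_cp_c$ is a distribution of mass $\omega$ with $\varphi(q_c^*)=\varphi^*$. Denote its support by $S_c$, and note that $S_C=\pi^{-1}(S_x)$ on the arcs inside $U$.

Let $\Lambda$ be the space of families $(z_c\in\mathbb R^{S_c})_{c\in U}$ with $\pi z_C=z_x$ on the arcs inside $U$. It is defined by rational equations. For every vector $y$ it contains the family $z_c(t)=\langle y,v_{c,t}\rangle$, and $y=u$ gives $(q_c^*)$. The vectors $v_{c_0,t}$ are linearly independent, so the projection $\Lambda\to\mathbb R^S$ is onto and has a rational linear section $s$.

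Take $q$ far along the minimizing sequence and a rational $z'\in\Lambda$ close to $(q_c^*)$. Then $z=z'+s(q-z'_{c_0})$ is rational, is close to $(q_c^*)$, and has $z_{c_0}=q$. Each $z_c$ is positive on $S_c$, and it sums to 1 because $U$ is connected. Thus each $z_c$ is a letter.

Consider an arc from $C\in U$ to $x\notin U$. Then $u\notin V_x$, so $h_C$ is not constant on some fibre of $\pi$. There are two cases.

Case 1. $S_C$ is not a union of fibres. Then $\pi z_C$ has mass greater than $\omega$, so it is reachable.

Case 2. $S_C$ is a union of fibres. Then $\pi z_C$ has mass $\omega$. The strict convexity of $-\ln$ gives $\varphi(\pi q_C^*)<\varphi^*$. By continuity $\varphi(\pi z_C)<\varphi^*$, so $\pi z_C$ is again reachable.

By ($*$) the letter $q$ is reachable, which is a contradiction.
\end{proof}

\begin{question}
Does the converse of Theorem~\ref{THMExact} hold? Equivalently, do palette symmetric polymorphisms characterize the power of $\SDP$?
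\end{question}

\section{The counterexample}\label{SECCounter}

In this section we prove Theorem~\ref{THMMain}. We define a template with three relations, analyse a long code test for the main one, and then reduce from Label Cover. At the end we merge the three relations into one.

\subsection{Leading forms and the template}

We write $\F=\{0,1,-1\}$ and identify a vector $\lambda\in\F^D$ with the linear form $u\mapsto\lambda\cdot u$. A \emph{leading form} of a function $F\colon\F^D\to\F$ is a nonzero $\lambda$ such that
$$\lambda\cdot u\in\{0,F(u)\}\quad\text{for every }u\in\F^D.$$

\begin{claim}\label{CLAIMForms}\
\begin{enumerate}
\item[(1)] Two distinct nonzero forms take opposite nonzero values on at least a $2/9$ fraction of all points. In particular, a function has at most one leading form.
\item[(2)] Suppose $\lambda$ is the leading form of $F$, and $\Phi$ is a linear map with $\lambda\circ\Phi\neq0$. Then $\lambda\circ\Phi$ is the leading form of $F\circ\Phi$.
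\end{enumerate}
\end{claim}

\begin{proof}
In (1) the fraction is $2/9$ for linearly independent forms and $2/3$ for opposite forms. Part (2) is immediate from the definition.
\end{proof}

From now on we fix
$$r=8,\qquad n=K=3^r,\qquad D=\F^2\times[n]\times\F^r.$$
These constants are chosen so that $3/(n-1)+3/K<10^{-3}$. The structures $\A_0$ and $\B_0$ have domain $\F$ and three relations. In both of them $\Zero$ is $\{0\}$ and $\Eq$ is equality. The coordinates of the third relation are indexed by $\F^D$, so its tuples are functions $\F^D\to\F$:
\begin{align*}
\Lead^{\A_0}&=\{u\mapsto u_d\mid d\in D\},\\
\Lead^{\B_0}&=\{F\mid F\text{ has a leading form}\}.
\end{align*}
The identity map is a homomorphism $\A_0\to\B_0$.

\begin{lem}\label{LEMBLP}
$\BLP$ solves $\PCSP(\A_0,\B_0)$.
\end{lem}

\begin{proof}
Define $\dig\colon\mathbb Z\to\F$ by $\dig(0)=0$ and $\dig(3^jb)=b\bmod3$ for $b$ not divisible by 3. Given a rational BLP solution with common denominator $m$, assign to each variable $x$ the value
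$$\dig\bigl(mp_x(1)-mp_x(-1)\bigr).$$
This satisfies all $\Zero$- and $\Eq$-constraints.

Let $C$ be a $\Lead$-constraint, and view $p_C$ as a distribution on $D$. Write $mp_C=3^jw$, where $w\in\mathbb Z^D$ has nonzero reduction $\lambda$ modulo 3. The variable at coordinate $u$ receives the value $\dig(\sum_dw_du_d)$, where each $u_d\in\{0,1,-1\}$ is read as an integer. If $\lambda\cdot u\neq0$, this value is $\lambda\cdot u$. Hence the resulting tuple has the leading form $\lambda$.
\end{proof}

\subsection{The test}

Let $L$ be a finite set and $f\colon\F^L\to\F$. For a map $\rho$ from $L$ to a finite set, put $f^\rho(u)=f(u\circ\rho)$. By Claim~\ref{CLAIMForms}(2), if $\lambda$ is the leading form of $f^\rho$ and $\sigma\lambda\neq0$, then $\sigma\lambda$ is the leading form of $f^{\sigma\circ\rho}$.

Given $x,y\in\F^L$, we define a distribution $\mathcal T(x,y)$ on maps $\rho\colon L\to D$. All choices are independent.
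\begin{enumerate}
\item[(1)] For each $c\in\F^2$ choose $w_c$ uniformly from the simplex of probability distributions on $[n]$.
\item[(2)] For each $i\in L$ put $c_i=(x_i,y_i)$, choose $t_i\in[n]$ according to $w_{c_i}$, and choose $k_i\in\F^r$ uniformly.
\item[(3)] Put $\rho(i)=(c_i,t_i,k_i)$.
\end{enumerate}
On each set $\{i\mid c_i=c\}$, the law of the $t_i$ is the equal-slices measure of \cite{Polymath}. We say that $f$ \emph{fails at $\rho$} if $f^\rho\notin\Lead^{\B_0}$.

The sets $\{(c,t)\}\times\F^r$ are the \emph{blocks} of $D$. A form $\lambda\in\F^D$ is \emph{flat} if it is constant on every block. The rounding of Lemma~\ref{LEMBLP} gives a flat form whenever $p_C$ is constant on blocks, as the expected frequencies of $\rho$ are. The next lemma, which is the main step of the proof, shows that no function $f$ can imitate this.

\begin{lem}\label{LEMFlat}
For all $f$, $x$, and $y$, the probability over $\rho\sim\mathcal T(x,y)$ that $f^\rho$ has a flat leading form is at most $3/(n-1)$.
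\end{lem}

\begin{proof}
Put $\rho_0(i)=(c_i,t_i)$. For $c\in\F^2$ and distinct $s,t\in[n]$, let $\mathcal E(c,\{s,t\})$ be the set of maps $\rho'\colon L\to\F^2\times[n]$ such that $f^{\rho'}$ has a leading form with support exactly $\{(c,s),(c,t)\}$. These sets are pairwise disjoint by Claim~\ref{CLAIMForms}(1). The law of $\rho_0$ is invariant under permutations of $\{c\}\times[n]$. Hence $q_c=\Pr[\rho_0\in\mathcal E(c,\{s,t\})]$ does not depend on $s$ and $t$, and
\begin{equation}\label{EQPairs}
\sum_cq_c\le\binom n2^{-1}.
\end{equation}

Fix $(c,t)$ and some $s\neq t$. Let $\sigma\colon D\to\F^2\times[n]$ forget the last coordinate, with the single exception $\sigma(c,t,0)=(c,s)$. Suppose $f^\rho$ has a flat leading form $\lambda$ with value $b\neq0$ on the block $(c,t)$. The block size $K$ is divisible by 3. So $\sigma\lambda$ equals $b$ at $(c,s)$, equals $-b$ at $(c,t)$, and vanishes elsewhere. Therefore $\sigma\circ\rho\in\mathcal E(c,\{s,t\})$.

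The map $\sigma\circ\rho$ is generated just like $\rho_0$, except that a $1/K$ share of the weight $w_c(t)$ is first moved to $w_c(s)$. This is an injective affine map of the simplex into itself. In the coordinates $(w_c(j))_{j\neq s}$ it is diagonal with determinant $1-1/K$. So the modified $w_c$ has density at most $K/(K-1)\le3/2$ with respect to the uniform law, and
$$\Pr[\sigma\circ\rho\in\mathcal E(c,\{s,t\})]\le\tfrac32\,q_c.$$
A leading form is nonzero on some block. Summing over all $(c,t)$ and using (\ref{EQPairs}), we get the bound $\frac32n\binom n2^{-1}=3/(n-1)$.
\end{proof}

For $a=(a_1,\dots,a_r)\in(\F^L)^r$ and $b\in\F^r$ we write $ba=\sum_jb_ja_j$. We say that $a$ \emph{anchors} the pair $(x,y)$ if the function
$$(b,\alpha,\beta)\mapsto f(ba+\alpha x+\beta y)$$
on $\F^r\times\F\times\F$ has a leading form whose restriction to $\F^r\times\{0\}\times\{0\}$ is nonzero.

\begin{lem}\label{LEMAnchor}
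Suppose $a\in(\F^L)^r$ is uniformly random. Then for all $f$, $x$, and $y$,
$$\Pr_a[a\text{ does not anchor }(x,y)]\le\Pr_{\rho\sim\mathcal T(x,y)}[f\text{ fails at }\rho]+10^{-3}.$$
\end{lem}

\begin{proof}
Choose $\rho\sim\mathcal T(x,y)$ and, independently, a uniformly random permutation $\psi_{c,t}$ of $\F^r$ for each block. Define $a$ by
$$(a_1(i),\dots,a_r(i))=\psi_{c_i,t_i}(k_i).$$
The $k_i$ are uniform and independent of each other and of all other choices, so $a$ is uniform. Define a linear map $\Phi\colon\F^{r+2}\to\F^D$ by
$$\Phi(b,\alpha,\beta)_{(c,t,k)}=b\cdot\psi_{c,t}(k)+(\alpha,\beta)\cdot c.$$
Then $f^\rho(\Phi(b,\alpha,\beta))=f(ba+\alpha x+\beta y)$.

Fix $\rho$ such that $f^\rho$ has a leading form $\lambda$ that is not flat. By Claim~\ref{CLAIMForms}(2), $a$ anchors $(x,y)$ unless the vector
$$z=\sum_{(c,t,k)\in D}\lambda_{(c,t,k)}\,\psi_{c,t}(k)\in\F^r$$
is zero. Choose a block $(c,t)$ on which $\lambda$ is not constant. Let $I\subseteq\F^r$ be the set where $\lambda$ takes its most frequent value $e$ in this block, and let $k_0\notin I$. Note that $|I|\ge K/3$.

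Condition on all values of all permutations, except those of $\psi_{c,t}$ on $I\cup\{k_0\}$. This fixes the set $\psi_{c,t}(I\cup\{k_0\})$. Hence $z$ is a fixed vector plus $(\lambda_{(c,t,k_0)}-e)\,\psi_{c,t}(k_0)$. The coefficient is nonzero, and $\psi_{c,t}(k_0)$ is uniform on a set of size $|I|+1$. So $z=0$ with probability at most $3/K$.

It remains to add the bound of Lemma~\ref{LEMFlat} and to recall that $3/(n-1)+3/K<10^{-3}$.
\end{proof}

\begin{lem}\label{LEMDecode}
Suppose
\begin{enumerate}
\item[(1)] $\mu$ is a distribution on $\F^L$ with $\mu(x)\ge\frac13\cdot3^{-|L|}$ for all $x$;
\item[(2)] for independent $x\sim\mu$ and uniform $y\in\F^L$, and for $\rho\sim\mathcal T(x,y)$, the function $f$ fails at $\rho$ with probability at most $10^{-3}$.
\end{enumerate}
Then there exists a nonzero $\ell\in\F^L$ such that
$$\Pr_{x\sim\mu}\bigl[\ell\cdot x\notin\{0,f(x)\}\bigr]\le0.014.$$
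\end{lem}

\begin{proof}
Put $\gamma=0.002$. By Lemma~\ref{LEMAnchor} we can fix $a$ that anchors the random pair $(x,y)$ with probability at least $1-\gamma$. In particular, the function $b\mapsto f(ba)$ has a leading form $\kappa\in\F^r$.

Define $h\colon\F^L\to\F$ as follows. If $(b,\alpha)\mapsto f(ba+\alpha x)$ has a leading form, then $h(x)$ is the value of this form at $(0,1)$. Otherwise $h(x)=0$.

Suppose $a$ anchors $(x,y)$, and let $\phi$ be the corresponding leading form. By Claim~\ref{CLAIMForms}, $\phi(b,0,0)=\kappa\cdot b$. Take any $x'=b'a+\alpha'x+\beta'y$. The composition of $\phi$ with the linear map $(b,\alpha)\mapsto(b+\alpha b',\alpha\alpha',\alpha\beta')$ is nonzero, so it is the leading form of $(b,\alpha)\mapsto f(ba+\alpha x')$. Thus $h(x')=\phi(b',\alpha',\beta')$. Consequently, every anchored pair satisfies
\begin{enumerate}
\item[(a)] $h(x+y)=h(x)+h(y)$;
\item[(b)] $h(x)\in\{0,f(x)\}$;
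\item[(c)] $h(y+a_j)-h(y)=\kappa_j$ for all $j\in[r]$.
\end{enumerate}

By (1), condition (a) fails for uniform $x$ and $y$ with probability at most $3\gamma$. We apply the usual Fourier analysis of the linearity test of \cite{BLR}. Let $\omega=e^{2\pi i/3}$, $H=\omega^h$, and $\widehat H(\ell)=\E_y\,\omega^{h(y)-\ell\cdot y}$. With uniform $x$ and $y$ we have
$$1-\tfrac32\cdot3\gamma\le\operatorname{Re}\E\bigl[H(x)H(y)\overline{H(x+y)}\bigr]=\sum_\ell|\widehat H(\ell)|^2\operatorname{Re}\widehat H(\ell).$$
Here $\sum_\ell|\widehat H(\ell)|^2=1$ and $\operatorname{Re}\widehat H(\ell)=1-\frac32\Pr_y[h(y)\neq\ell\cdot y]$. Hence there is $\ell$ with $\Pr_y[h(y)\neq\ell\cdot y]\le3\gamma$.

Choose $j$ with $\kappa_j\neq0$. Condition (c) holds for at least a $1-\gamma$ fraction of all $y$. Since $7\gamma<1$, for one such $y$ the functions $h$ and $\ell$ agree at both $y$ and $y+a_j$. Then $\ell\cdot a_j=\kappa_j$, so $\ell\neq0$.

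Finally, let $x\sim\mu$ and let $y$ be uniform, so that $x+y$ is uniform as well. With probability at least $1-7\gamma$, the pair $(x,y)$ is anchored and $h$ agrees with $\ell$ at $y$ and $x+y$. In this event (a) and (b) give $\ell\cdot x=h(x)\in\{0,f(x)\}$.
\end{proof}

\subsection{Reduction from Label Cover}

A \emph{Label Cover instance} with label sets $L$ and $L'$ is a bipartite multigraph with sides $V$ and $U$, in which all vertices of $V$ have the same degree and every edge $e$ carries a map $\sigma_e\colon L\to L'$. Labels $i_v\in L$ and $i_u\in L'$ satisfy the edge $e=(v,u)$ if $\sigma_e(i_v)=i_u$. The instance is \emph{$\xi$-smooth} if, for every $v\in V$ and all distinct $i,i'\in L$, at most a $\xi$ fraction of the edges $e$ at $v$ have $\sigma_e(i)=\sigma_e(i')$.

\begin{thm}[\cite{Khot}, see also Appendix D in \cite{FGRW}]\label{THMLabelCover}
For every $\xi>0$ there exist finite sets $L$ and $L'$ such that the following problem is NP-hard. Given a $\xi$-smooth Label Cover instance with these label sets, distinguish the case when some labelling satisfies all edges from the case when no labelling satisfies more than a $\xi$ fraction of them.
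\end{thm}

Fix a rational $\eps\in(0,1)$, put $\xi=\eps/10$, and take an instance from Theorem~\ref{THMLabelCover}. Our variables are the pairs $(v,x)\in V\times\F^L$ and $(u,x')\in U\times\F^{L'}$. Thus an assignment is a family of functions $f_v\colon\F^L\to\F$ and $f_u\colon\F^{L'}\to\F$. For $v\in V$, let $\mu_v$ be the average of the following three distributions on $\F^L$:
\begin{itemize}
\item the uniform distribution;
\item the distribution $\nu$, in which each coordinate independently is set to 0 with probability $1-\eps$ and is chosen uniformly otherwise;
\item the distribution of $x'\circ\sigma_e$ for a uniformly random edge $e$ at $v$ and uniform $x'\in\F^{L'}$.
\end{itemize}

We define three instances over these variables. In each of them the weight of a constraint is the probability that it is generated by the following rule, starting from a uniform $v\in V$.
\begin{itemize}
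\item $\mathcal I_{\Lead}$: choose $x\sim\mu_v$, a uniform $y$, and $\rho\sim\mathcal T(x,y)$. Require $f_v^\rho\in\Lead$, that is, apply $\Lead$ to the variables $(v,z\circ\rho)$ for $z\in\F^D$.
\item $\mathcal I_{\Zero}$: choose $x\sim\nu$. Require $f_v(x)=0$.
\item $\mathcal I_{\Eq}$: choose an edge $e=(v,u)$ and $x'\in\F^{L'}$ uniformly. Require $f_v(x'\circ\sigma_e)=f_u(x')$.
\end{itemize}
The sets $L$, $L'$, and $D$ have constant size. The probabilities in $\mathcal T(x,y)$ are rational constants, because they come from averaging monomials over a simplex. Hence the three instances can be built in polynomial time.

\begin{lem}\label{LEMComplete}
Suppose some labelling satisfies all edges. Then one assignment into $\A_0$ has value 1 on $\mathcal I_{\Lead}$ and $\mathcal I_{\Eq}$, and value at least $1-\eps$ on $\mathcal I_{\Zero}$.
\end{lem}

\begin{proof}
Put $f_v(x)=x_{i_v}$ and $f_u(x')=x'_{i_u}$. Then $f_v^\rho(z)=z_{\rho(i_v)}$ and $f_v(x'\circ\sigma_e)=x'_{i_u}$. For $x\sim\nu$ we have $x_{i_v}=0$ with probability at least $1-\eps$.
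\end{proof}

\begin{lem}\label{LEMSound}
Suppose an assignment into $\B_0$ has value at least $1-10^{-4}$ on each of the three instances. Then some labelling satisfies more than a $\xi$ fraction of the edges.
\end{lem}

\begin{proof}
Call $v\in V$ \emph{good} if, in each of the three instances, the constraint generated from $v$ is violated with probability at most $10^{-3}$. By Markov's inequality, at least a $0.7$ fraction of $V$ is good.

Let $v$ be good, and let $\ell_v\neq0$ be the form given by Lemma~\ref{LEMDecode} for $f_v$ and $\mu_v$. Under each of the three distributions that make up $\mu_v$ we have
\begin{equation}\label{EQAgree}
\Pr\bigl[\ell_v\cdot x\notin\{0,f_v(x)\}\bigr]\le0.042.
\end{equation}
Combining (\ref{EQAgree}) with the $\Zero$-constraints gives
$$\tfrac23\Bigl(1-(1-\eps)^{|\supp\ell_v|}\Bigr)=\Pr_{x\sim\nu}[\ell_v\cdot x\neq0]\le0.043.$$
If $|\supp\ell_v|\ge1/\eps$, the left-hand side exceeds $0.4$. Hence $|\supp\ell_v|<1/\eps$. Label $v$ by any $i_v\in\supp\ell_v$.

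For $u\in U$ and $\lambda\in\F^{L'}$, let $\err_u(\lambda)$ be the fraction of all $x'$ with $\lambda\cdot x'\notin\{0,f_u(x')\}$. By (\ref{EQAgree}) and the $\Eq$-constraints, the average of $\err_u(\sigma_e\ell_v)$ over the edges $e=(v,u)$ at $v$ is at most $0.043$. Call such an edge \emph{good} if
$$\err_u(\sigma_e\ell_v)<\tfrac19\qquad\text{and}\qquad\sigma_e(i_v)\in\supp(\sigma_e\ell_v).$$
The first condition fails for at most a $9\cdot0.043=0.387$ fraction of the edges at $v$. The second fails only if $\sigma_e$ identifies $i_v$ with another element of $\supp\ell_v$. By smoothness this happens for at most a $\xi/\eps=0.1$ fraction of them. So at least half of the edges at $v$ are good, and at least a $0.35$ fraction of all edges are good.

By Claim~\ref{CLAIMForms}(1), distinct nonzero forms satisfy $\err_u(\lambda)+\err_u(\lambda')\ge2/9$. Therefore all good edges $e=(v,u)$ at a vertex $u$ give the same nonzero form $\sigma_e\ell_v$. Its support has fewer than $1/\eps$ elements. Label $u$ by a uniformly random one, and label all remaining vertices arbitrarily. Each good edge is satisfied with probability at least $\eps$. Hence some labelling satisfies at least a $0.35\eps>\xi$ fraction of the edges.
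\end{proof}

\subsection{Main result}

\begin{RestateMain}
For every $\eta>0$ there exists a PCSP template $(\A,\B)$ with one relation and $|A|=|B|=3$ such that
\begin{enumerate}
\item[(1)] $\BLP$, and therefore $\SDP$, solves $\PCSP(\A,\B)$;
\item[(2)] for every $\eps>0$ it is NP-hard to distinguish instances with $\val_{\A}(\mathcal I)\ge1-\eps$ from instances with $\val_{\B}(\mathcal I)\le\eta$.
\end{enumerate}
\end{RestateMain}

\begin{proof}
Choose $m\ge1$ with $(1-10^{-4})^m\le\eta$. Let $\A$ and $\B$ have domain $\F$ and the single relation $(\Lead\times\Zero\times\Eq)^m$, interpreted in $\A_0$ and $\B_0$, respectively. A constraint of the new template is a conjunction of $3m$ old constraints. Taking marginals turns a BLP solution of a new instance into a BLP solution of these old constraints. So (1) follows from Lemma~\ref{LEMBLP}.

For (2), run the reduction with a rational parameter $\eps'\in(0,1)$ such that $\eps'\le\eps/m$. Generate a constraint of $\mathcal I$ by drawing $m$ constraints from each of $\mathcal I_{\Lead}$, $\mathcal I_{\Zero}$, and $\mathcal I_{\Eq}$ independently and concatenating them. As $m$ is a constant, $\mathcal I$ has polynomial size. An assignment with values $s_1,s_2,s_3$ on the three instances has value $(s_1s_2s_3)^m$ on $\mathcal I$.

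If the Label Cover instance is satisfiable, then $\val_{\A}(\mathcal I)\ge(1-\eps')^m\ge1-\eps$ by Lemma~\ref{LEMComplete}. In the other case of Theorem~\ref{THMLabelCover}, Lemma~\ref{LEMSound} shows that every assignment into $B$ has some $s_i<1-10^{-4}$. Then $\val_{\B}(\mathcal I)\le\eta$.
\end{proof}

The weights of $\mathcal I$ have a common denominator of polynomial magnitude, so they can be replaced by repetitions of constraints. We have made no attempt to reduce the arity of the relation, which is enormous. The proof relies on the uniqueness of leading forms, and this uniqueness fails for functions on a Boolean cube. We therefore leave the following case open.

\begin{question}
Does Conjecture~\ref{CONJ} hold for templates with $|A|=|B|=2$?
\end{question}

\end{document}
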